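# A strictly local, interacting and asymptotically complete massless quantum field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Haag–Kastler net on two-dimensional Minkowski space that is asymptotically complete in the sense of Buchholz's collision theory for massless waves and has a non-trivial scattering operator. The vacuum is cyclic for the algebra of every double cone. The scattering operator is the one proposed by Zamolodchikov for the flow from the tricritical to the critical Ising model. The main step is a bound on form factors that holds for all particle numbers. The same proof gives observables in arbitrarily small double cones for a massive model with rapidity-dependent S-matrix.

## 1. Introduction and results

Can a local relativistic quantum field theory of massless particles be both interacting and asymptotically complete? This is the question behind the work of Dybalski and Tanimoto [DT]. They found two-dimensional examples with S-matrix $e^{i\kappa M^2}$, but with observables localized only in unbounded wedges. We answer the question affirmatively with strict locality.

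### Previous results

*Massless models.* Large families of interacting, asymptotically complete wedge-local theories were constructed by Tanimoto [T1] and by Bischoff and Tanimoto [BT1, BT2]. For one family the local algebras were computed in [T1], and the local part turned out to have trivial S-matrix. Strict locality of the other families was left open and identified there as the main difficulty. Conformal nets give no example, since their waves do not interact [T2]. To my knowledge no strictly local example was known.

*Massive models.* Lechner [Le] and Alazzawi and Lechner [AL] constructed local, asymptotically complete integrable models using modular nuclearity for wedges, a method that needs a mass gap. For rapidity-dependent S-matrices it gives observables in double cones above a minimal size. Observables in all double cones were known for constant S-matrices, such as those of the Ising and Federbush models [BC, T3].

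*Form factors.* Kozlowski [Ko] proved convergence of the form factor series for spacelike two-point functions of the sinh-Gordon model. The Wightman axioms have been derived from these series only under a further convergence assumption [KS]. Bostelmann and Cadamuro [BC] gave criteria for form factors to define operators affiliated with local algebras, and verified them for the massive Ising model.

### The model

Write points as $x=(u,v)$, with $u=x^0-x^1$ and $v=x^0+x^1$. The right wedge is $W=\{u<0<v\}$, and $W'=-W$.

Let $\mathcal F$ be the fermionic Fock space over $L^2(\mathbb R_+,dp)$ and $\mathcal F_0$ its even part. Put
$$\mathcal K=\mathcal F\otimes\mathcal F\ \supset\ \mathcal H=\mathcal F_0\otimes\mathcal F_0 .$$
All vacuum vectors are denoted by $\Omega$. A vector in $\mathcal K$ has wave functions $\Psi(\mathbf p;\mathbf q)$, antisymmetric in $\mathbf p\in\mathbb R_+^r$ and in $\mathbf q\in\mathbb R_+^l$, with $\|\Psi\|^2=\sum_{r,l}\frac1{r!\,l!}\int|\Psi|^2$. Put $P=\sum p_i$ and $Q=\sum q_j$. For $\kappa>0$ define the multiplication operators
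$$U(u,v)=e^{i(uP+vQ)},\qquad S=\prod_{i,j}\varphi(\kappa p_iq_j),\qquad \varphi(z)=\frac{1+iz}{1-iz}.$$
The Hamiltonian is $H=P+Q$. We write $\alpha_x=\operatorname{Ad}U(x)$.

Let $c(k)=a(k)$ for $k>0$ and $c(k)=a^*(-k)$ for $k<0$. The Majorana field $\psi(h)=\int h(k)c(k)\,dk$ satisfies $\|\psi(h)\|\le\sqrt2\|h\|_2$. Let $L_\pm$ be the space of functions $h(k)=\int g(u)e^{-iuk}du$ with $g\in L^2(\mathbb R_\pm)$. It is the Hardy space of the half-plane $\mathbb C_\mp$.

Let $\mathcal A_\pm$ be the von Neumann algebra on $\mathcal F_0$ generated by the $\psi(h)\psi(h')$ with $h,h'\in L_\pm$. These are the half-line algebras of the chiral Ising net. As in every Möbius covariant net, $\Omega$ is cyclic for both and $\mathcal A_-'=\mathcal A_+$ [GF].

Following [T1], define on $\mathcal H$
$$\mathcal M=(\mathcal A_-\otimes1)\vee S(1\otimes\mathcal A_+)S^* .$$
For a non-empty double cone $O=(W+a)\cap(W'+b)$ put
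$$\mathfrak A(O)=\alpha_a(\mathcal M)\cap\alpha_b(\mathcal M').$$

**Theorem 1.** *For every $\kappa>0$ the following hold.*

1. *The net $\mathfrak A$ is isotonous, local and Poincaré covariant, with positive energy and unique vacuum $\Omega$.*
2. *$\Omega$ is cyclic and separating for $\mathfrak A(O)$ for every double cone $O$. Moreover $\mathcal M=\bigvee_{O\subset W}\mathfrak A(O)$, and the net satisfies Haag duality and the Bisognano–Wichmann property.*
3. *The net is asymptotically complete, $\mathcal H^{\rm in}=\mathcal H^{\rm out}=\mathcal H$. Its scattering operator is $S$, which is not a multiple of the identity.*
4. *There is an explicit non-zero pointlike field $\Theta$, defined as a quadratic form, with tempered two-point function. For real $g\in C_c^\infty(O)$, the form $\Theta(g)$ determines a closed symmetric operator affiliated with $\mathfrak A(O)$.*

The new statements are 2 and 4. They turn a wedge-local model of the type considered in [DT, T1] into a local theory. Since $M^2=4PQ$, we have $|S-e^{i\kappa M^2/2}|\le\frac23(\kappa PQ)^3$. So at low energies the S-matrix agrees with that of [DT] up to third order.

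For masses $\mu_1,\mu_2\ge0$ put
$$U_\mu(u,v)=U(u,v)\exp\tfrac i4\Big(v\mu_1^2\sum p_i^{-1}+u\mu_2^2\sum q_j^{-1}\Big).$$

**Theorem 2.** *Statements 1, 2 and 4 remain true when $U$ is replaced by $U_\mu$.*

We have $\varphi(e^\theta)=-\tanh\frac12(\theta-\frac{i\pi}2)$. For positive masses, Theorem 2 therefore concerns the part of the $SU(3)_2$ homogeneous sine-Gordon model [CFK] that is even in both species. It shows that this net has no minimal length.

### Method and sources

The S-matrix is due to Zamolodchikov [Za]. Its form factor equations, the minimal form factor and the first solutions are due to Delfino, Mussardo and Simonetti [DMS]. Closed formulas appear in [MS, HDT]. The polynomial $R$ below is, up to elementary factors, the determinant of Castro-Alvaredo, Fring and Korff [CFK].

We read this determinant as the resultant of two real-rooted polynomials. This reduces the convergence problem to the stability of a classical two-component gas (Section 4). The idea of combining form factors with affiliation to wedge intersections, and of using odd power sums to get cyclicity, comes from [BC]. Our argument needs a summable bound only for the single vector $\Theta(g)\Omega$. All form factor identities that we use are proved below.

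A dilation reduces both theorems to $\kappa=1$, which we assume from now on.

## 2. Wedge algebras and scattering

Put $s(k,\mathbf q)=\prod_j\varphi(kq_j)$, $\psi_1=\psi\otimes1$ and $\psi_2=1\otimes\psi$, and define $c_1,c_2$ likewise.

Let $\mathcal S_0(\mathbb R^N)$ be the space of Schwartz functions vanishing to infinite order on all coordinate hyperplanes. Call a function a *multiplier* if it is smooth off these hyperplanes and each of its derivatives is bounded by a polynomial in the $|k_i|$ and $|k_i|^{-1}$. Multipliers act continuously on $\mathcal S_0$.

Put $\mathcal T_\pm=L_\pm\cap\mathcal S_0(\mathbb R)$. Its elements decay rapidly in the closed half-plane $\overline{\mathbb C_\mp}$. It is dense in $L_\pm$: multiply a Schwartz function in $L_\pm$ by $\exp(-\varepsilon(\pm ik)^{-1/2})$ and let $\varepsilon\downarrow0$.

We use four families of bounded operators on $\mathcal K$, each closed under adjoints:
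$$\mathcal G=\psi_1(\mathcal T_-)\cup S\psi_2(\mathcal T_+)S^*,\qquad \tilde{\mathcal G}=S\psi_1(\mathcal T_+)S^*\cup\psi_2(\mathcal T_-).$$
The operator $S$ commutes with $U$, and $\alpha_x$ multiplies the arguments of $\psi_1$ and $\psi_2$ by $e^{-iuk}$ and $e^{-ivk}$. Hence, family by family,
$$\alpha_x(\mathcal G)\subset\mathcal G,\qquad \alpha_{-x}(\tilde{\mathcal G})\subset\tilde{\mathcal G}\qquad(x\in\overline W).\tag{1}$$

The rest of this section is essentially contained in [T1]. We include the short proofs.

**Lemma 3.** *$(\mathcal M,U,\Omega)$ is a Borchers triple, and $\mathcal M'=S(\mathcal A_+\otimes1)S^*\vee(1\otimes\mathcal A_-)$.*

*Proof.* Call the last algebra $\tilde{\mathcal M}$. For fixed $\mathbf q$, the operator $S\psi_1(h)S^*$ acts as $\psi(h/s(\cdot,\mathbf q))$. The function $1/s(\cdot,\mathbf q)$ is bounded and holomorphic in $\mathbb C_-$, so multiplication by it preserves $L_+$. Thus $S(\mathcal A_+\otimes1)S^*$ commutes with $\mathcal A_-\otimes1$. The same holds with the factors exchanged, so $\tilde{\mathcal M}\subset\mathcal M'$.

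The operator $S$ is the identity on $\mathcal F_0\otimes\Omega$ and on $\Omega\otimes\mathcal F_0$. For $X=(A\otimes1)S(1\otimes B)S^*$ this gives
$$X\Omega=(A\otimes B)\Omega,\qquad X^*\Omega=S(A\otimes B)^*\Omega .$$
The same formulas hold for $X=(1\otimes B)S(A\otimes1)S^*$. So $\Omega$ is cyclic for $\mathcal M$ and $\tilde{\mathcal M}$, and with (1) we have a Borchers triple.

Let $T,\tilde T,T_0$ be the closed Tomita operators of $\mathcal M$, $\tilde{\mathcal M}$ and $\mathcal A_-\bar\otimes\mathcal A_+$. That of $\mathcal A_+\bar\otimes\mathcal A_-$ is $T_0^*$. The formulas above and Kaplansky's density theorem give $T\supset ST_0$ and $\tilde T\supset ST_0^*$. Tomita operators equal their inverses, so
$$\tilde T\supset T_0^*S^*=(ST_0)^*\supset T^*\supset\tilde T .$$
Thus $\tilde{\mathcal M}\subset\mathcal M'$ have the same modular conjugation $J$. Then $\tilde{\mathcal M}=J\tilde{\mathcal M}'J\supset J\mathcal MJ=\mathcal M'$. ∎

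By Borchers' theorem [Bo], the modular group of $\mathcal M$ acts on the translations as the boosts. It thereby extends $U$ to the Poincaré group, and statement 1 follows.

We next compute the scattering states of [DT, §2]. The spaces of waves are $\mathcal H_+=\mathcal F_0\otimes\Omega$ and $\mathcal H_-=\Omega\otimes\mathcal F_0$. Asymptotic fields are limits of averages along light rays. An operator invariant under the relevant lightlike translations is therefore its own asymptotic field.

For outgoing states use $A\otimes1\in\mathcal M$ and $1\otimes B\in\mathcal M'$. For incoming states use $S(A\otimes1)S^*\in\mathcal M'$ and $S(1\otimes B)S^*\in\mathcal M$. By density,
$$\Psi_+\overset{\rm out}\times\Psi_-=\Psi_+\otimes\Psi_-,\qquad \Psi_+\overset{\rm in}\times\Psi_-=S(\Psi_+\otimes\Psi_-).\tag{2}$$
These states depend only on the vectors $\Psi_\pm$. Once statement 2 is known, they can be built from strictly local operators, and so they are Buchholz's collision states [Bu] for $\mathfrak A$. Statement 3 will thus follow from (2).

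## 3. The form factors

### The minimal form factor

Let $d\nu(t)=dt/\pi(1+t^2)$ on $(0,\infty)$. We use the elementary integral
$$\int\log(1+y^2t^2)\,d\nu(t)=\log(1+y)\qquad(y\ge0).\tag{3}$$
Define a holomorphic function without zeros on $\mathbb C\setminus[0,\infty)$ by
$$f(z)=\exp\Big(-\int\log(1-zt)\,d\nu(t)\Big).$$
It satisfies $f(\bar z)=\overline{f(z)}$ and
$$f(z)f(-z)=(1\mp iz)^{-1}\qquad(z\in\mathbb C_\pm).\tag{4}$$
Indeed, on the imaginary axis (4) is (3).

The definition gives $|f(z)|^{-1}\le C(1+|z|)^{1/2}$, and then (4) gives the same bound for $|f(z)|$. For non-zero real $p,q$ put
$$f_\pm(p,q)=\lim_{\varepsilon\downarrow0}f\big((p\pm i\varepsilon)q\big).$$
These functions are symmetric in $p$ and $q$. They are multipliers: apply Cauchy's estimates to $f^{\pm1}$ on the negative axis, and use (4) on the positive axis. By (4),
$$f_\pm(k,q)f_\pm(-k,q)=(1\mp ikq)^{-1}\qquad(k>0,\ q\ne0),\tag{5}$$
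$$\frac{f_+(p,q)}{f_-(p,q)}=\begin{cases}\varphi(pq)&p,q>0,\\ \varphi(pq)^{-1}&p,q<0,\\ 1&pq<0.\end{cases}\tag{6}$$

### The resultant

Now let $\mathbf p\in\mathbb R^{2n}$ and $\mathbf q\in\mathbb R^{2m}$ have entries of either sign, with sums $P$ and $Q$. Put $D_{\mathbf p}(t)=\prod_i(1+tp_i)=\sum_je_j(\mathbf p)t^j$. If $n\ge1$ and $P\neq0$, factor the odd part of this polynomial over $\mathbb C$:
$$\tfrac12\big(D_{\mathbf p}(t)-D_{\mathbf p}(-t)\big)=tP\,Z_{\mathbf p}(t),\qquad Z_{\mathbf p}(t)=\prod_{a=1}^{n-1}(1+\xi_at^2).$$
Similarly write $Z_{\mathbf q}(t)=\prod_{b=1}^{m-1}(1+\eta_bt^2)$. Define
$$R(\mathbf p;\mathbf q)=P^mQ^n\prod_{a,b}(1+\xi_a\eta_b)\quad(n,m\ge1),\qquad R=0\quad(nm=0).$$

The double product is symmetric in the $\xi_a$ and has degree $m-1$ in each. So it has degree at most $m-1$ in their elementary symmetric functions, which are $e_{2j+1}(\mathbf p)/P$. The corresponding statement holds for the $\eta_b$. Hence $R$ extends to a polynomial, symmetric in $\mathbf p$ and in $\mathbf q$. Also $R(-\mathbf p;-\mathbf q)=(-1)^{n+m}R(\mathbf p;\mathbf q)$.

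Adjoining a pair $(k,-k)$ to $\mathbf p$ leaves $P$ unchanged and multiplies $D_{\mathbf p}$ by $1-k^2t^2$. It therefore adjoins $-k^2$ to the list of the $\xi_a$, and multiplies $R$ by $QZ_{\mathbf q}(ik)$:
$$R(k,-k,\mathbf p;\mathbf q)=\frac{D_{\mathbf q}(ik)-D_{\mathbf q}(-ik)}{2ik}\,R(\mathbf p;\mathbf q).$$
This also holds when $\mathbf p$ or $\mathbf q$ is empty, since both sides then vanish.

Put $G^\pm(\mathbf p;\mathbf q)=R(\mathbf p;\mathbf q)\prod_{i,j}f_\pm(p_i,q_j)$. With (5) we obtain, for $k>0$,
$$\pm ik\,G^\pm(k,-k,\mathbf p;\mathbf q)=\frac{s(k,\mathbf q)^{\pm1}-1}2\,G^\pm(\mathbf p;\mathbf q).\tag{7}$$
The same identity holds with the roles of $\mathbf p$ and $\mathbf q$ exchanged.

Finally, for positive momenta define
$$F(\mathbf p;\mathbf q)=(2\pi)^{-n-m}\,\Pi(\mathbf p)\Pi(\mathbf q)\,G^+(\mathbf p;\mathbf q),\qquad \Pi(\mathbf p)=\prod_{i<j}\frac{p_i-p_j}{p_i+p_j}.$$
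This will be the wave function of $\Theta\Omega$.

## 4. The main estimate

**Theorem 4.** *Let $\lambda=(1+\sqrt2)/2\pi$. For $n,m\ge1$ and all $\mathbf p\in\mathbb R_+^{2n}$, $\mathbf q\in\mathbb R_+^{2m}$ we have $R(\mathbf p;\mathbf q)>0$ and*
$$|F(\mathbf p;\mathbf q)|^2\le(1+PQ)^2\prod_{i=1}^{2n}\frac{\lambda Q}{1+p_iQ}\prod_{j=1}^{2m}\frac{\lambda P}{1+q_jP}.\tag{8}$$
*Consequently, summing over all particle numbers,*
$$\|1_{\{H\le E\}}F\|^2\le(1+E^2)^3.\tag{9}$$

*Proof. Step 1: the roots are real.* As $t$ runs from $0$ to $\infty$, the argument $\sum_i\arctan(tp_i)$ of $D_{\mathbf p}(it)$ increases from $0$ to $n\pi$. So $\operatorname{Im}D_{\mathbf p}(it)=tPZ_{\mathbf p}(it)$ has $n-1$ positive zeros. Hence $\xi_a=x_a^2$ with $x_a>0$. Likewise $\eta_b>0$, and so $R>0$.

*Step 2: a bound on $R$.* Let $D^{\rm e}$ and $D^{\rm o}=tPZ_{\mathbf p}$ be the even and odd parts of $D_{\mathbf p}$, and let $t>0$. Since $e_{j+1}\le Pe_j$, we have $D^{\rm o}\le tPD^{\rm e}$ and $D^{\rm e}\le1+tPD^{\rm o}$. As $Z_{\mathbf p}\ge1$, this gives $Z_{\mathbf p}\le D^{\rm e}\le(1+t^2P^2)Z_{\mathbf p}$. Adding $D^{\rm o}$, we find
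$$\frac{D_{\mathbf p}(t)}{(1+tP)^2}\le Z_{\mathbf p}(t)\le\frac{D_{\mathbf p}(t)}{1+tP}\le\frac{D_{\mathbf p}(t)}{\sqrt{1+t^2P^2}}.\tag{10}$$

Use the upper bound for $Z_{\mathbf q}$ and then the lower bound for $Z_{\mathbf p}$:
$$\prod_{a,b}(1+\xi_a\eta_b)=\prod_aZ_{\mathbf q}(x_a)\le\frac{\prod_{a,j}(1+x_aq_j)}{Z_{\mathbf p}(Q)^{1/2}}\le\frac{1+PQ}{D_{\mathbf p}(Q)^{1/2}}\prod_{a,j}(1+x_aq_j).$$
For each $q>0$, (3) and the upper bound in (10) give
$$\sum_a\log(1+x_aq)=\int\log Z_{\mathbf p}(qt)\,d\nu(t)\le-\sum_i\log f(-p_iq)-\tfrac12\log(1+qP).$$
Combining the last two displays,
$$R\le(1+PQ)\prod_i\Big(\frac Q{1+p_iQ}\Big)^{1/2}\prod_j\Big(\frac P{1+q_jP}\Big)^{1/2}\prod_{i,j}\frac1{f(-p_iq_j)}.\tag{11}$$

*Step 3: stability.* We claim that
$$|\Pi(\mathbf p)\Pi(\mathbf q)|\prod_{i,j}\frac{|f_+(p_i,q_j)|}{f(-p_iq_j)}\le(1+\sqrt2)^{n+m}.\tag{12}$$
We use the classical Fisher–Ruelle device of bounding a repulsive potential from below by one of positive type. For $0\le\gamma\le\pi/2$ put
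$$V_\gamma(\theta)=\frac12\log\frac{\cosh\theta+\sin\gamma}{\cosh\theta-\sin\gamma}.$$
This increases with $\gamma$, and $V:=V_{\pi/2}=\log|\coth(\theta/2)|$. For $\gamma<\pi/2$ we have $\partial_\gamma V_\gamma=\operatorname{Re}\big(1/\cosh(\theta+i\gamma)\big)$. The Fourier transform of $1/\cosh\theta$ is $\pi/\cosh(\pi\omega/2)$. Shifting the contour and integrating in $\gamma$ gives
$$\hat V_\gamma(\omega)=\frac{\pi\sinh\gamma\omega}{\omega\cosh(\pi\omega/2)}.$$

Write $p_i=e^{\theta_i}$ and $q_j=e^{-\theta'_j}$. Then $\log|\Pi(\mathbf p)|=-\sum_{i<i'}V(\theta_i-\theta_{i'})$, and similarly for $\mathbf q$. The substitution $t=e^{-\tau}$ gives
$$\log\frac{|f_+(p_i,q_j)|}{f(-p_iq_j)}=\int\log\Big|\frac{1+p_iq_jt}{1-p_iq_jt}\Big|\,d\nu(t)=\chi(\theta_i-\theta_j'),\qquad \chi:=V*\frac1{2\pi\cosh}.$$
Since $\frac12\tanh2y\le y\le\sinh y$ for $y\ge0$,
$$0\le\hat\chi(\omega)=\frac{\pi\cdot\frac12\tanh(\pi\omega/2)}{\omega\cosh(\pi\omega/2)}\le\hat V_{\pi/4}(\omega).$$

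Put $\rho(\omega)=\sum_ie^{i\omega\theta_i}$ and $\rho'(\omega)=\sum_je^{i\omega\theta'_j}$. Then
$$\begin{aligned}\sum_{i,j}\chi(\theta_i-\theta'_j)&=\frac1{2\pi}\int\hat\chi\,\rho\,\overline{\rho'}\,d\omega\le\frac1{4\pi}\int\hat V_{\pi/4}\big(|\rho|^2+|\rho'|^2\big)d\omega\\&=(n+m)V_{\pi/4}(0)+\sum_{i<i'}V_{\pi/4}(\theta_i-\theta_{i'})+\sum_{j<j'}V_{\pi/4}(\theta'_j-\theta'_{j'}).\end{aligned}$$
Now $V_{\pi/4}\le V$ and $V_{\pi/4}(0)=\log(1+\sqrt2)$. This proves (12). Multiplying (11) and (12) gives (8).

*Step 4: summation.* If $P,Q\le E$, the right side of (8) increases when $P$ and $Q$ are replaced by $E$. Each variable then contributes at most $\int_0^E\lambda E(1+pE)^{-1}dp=\lambda\ell$, where $\ell=\log(1+E^2)$. Thus
$$\|1_{\{H\le E\}}F\|^2\le(1+E^2)^2\sum_{n,m}\frac{(\lambda\ell)^{2n+2m}}{(2n)!\,(2m)!}\le(1+E^2)^{2+2\lambda}.$$
Since $2\lambda<1$, (9) follows. ∎

## 5. A field localized at a point

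Let $\mathcal D\subset\mathcal K$ consist of the vectors of bounded particle number whose wave functions, extended by zero, lie in $\mathcal S_0$. It is invariant under $S^{\pm1}$, $U(x)$ and $\psi_i(h)$ for $h\in\mathcal S_0(\mathbb R)$.

Let $A$ be a sesquilinear form on $\mathcal D$, and let $X$ and $X^*$ preserve $\mathcal D$. We say that $A$ *commutes* with $X$ if $\langle X^*\Phi,A\Psi\rangle=\langle\Phi,AX\Psi\rangle$ for all $\Phi,\Psi\in\mathcal D$. Such operators $X$ form an algebra.

**Proposition 5.** *There is a hermitian form $\Theta$ on $\mathcal D$ that commutes with $\mathcal G\cup\tilde{\mathcal G}$ and satisfies $\langle\Phi,\Theta\Omega\rangle=\langle\Phi,F\rangle$ for $\Phi\in\mathcal D$.*

All sums in the proof are finite.

*Proof. Kernels.* Let $K(\mathbf p;\mathbf q)$ be a family of continuous functionals on the spaces $\mathcal S_0(\mathbb R^{r+l})$, antisymmetric in $\mathbf p$ and in $\mathbf q$. Consider lists $\mathbf p=(\mathbf p^>,\mathbf p^<)$ and $\mathbf q=(\mathbf q^>,\mathbf q^<)$ with the positive entries first. Write $c_1(\mathbf p)=c_1(p_1)c_1(p_2)\cdots$, and let $\#$ denote the length of a list. Then $K$ defines a form $A$ on $\mathcal D$ through the matrix elements
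$$\langle\Omega,c_1(\mathbf p^>)c_2(\mathbf q^>)\,A\,c_1(\mathbf p^<)c_2(\mathbf q^<)\Omega\rangle=(-1)^{\#\mathbf p^<+\#\mathbf q^<}K(\mathbf p;\mathbf q).\tag{13}$$

Introduce the antisymmetric distributions
$$d(k,k')=-\operatorname{sgn}(k)\,\delta(k+k'),\qquad w^\pm(k,k')=\frac1{2\pi}\,\frac{k-k'}{k+k'\pm i0}.$$
If $w^0$ denotes the corresponding principal value, then
$$w^\pm=w^0\pm i|k|\,d.\tag{14}$$

A *matching* $\pi$ is a partition of the $p$-variables into pairs, together with a partition of the $q$-variables into pairs. Its sign is the product of the two Pfaffian signs. For a pair $e\in\pi$, let $d_e$ and $w_e^\pm$ be the above distributions in the two variables of $e$, taken in their order in the list. For $C\subset\pi$, let $G^\pm_C$ be $G^\pm$ with the variables in $C$ deleted. Put
$$K^\pm=\sum_\pi\operatorname{sgn}\pi\sum_{C\subset\pi}G_C^\pm\prod_{e\in C}d_e\prod_{e\in\pi\setminus C}w_e^\pm .\tag{15}$$
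This is zero unless $\#\mathbf p$ and $\#\mathbf q$ are even. Each term is a multiplier times a tensor product of distributions in disjoint variables, so it is well defined on $\mathcal S_0$. The sum is antisymmetric in $\mathbf p$ and in $\mathbf q$.

Let $A^\pm$ be the forms with kernels $K^\pm$, and set $\Theta=A^+$. If all variables are positive, only $C=\emptyset$ contributes. Schur's identity $\operatorname{Pf}\big(\frac{p_i-p_j}{p_i+p_j}\big)=\Pi(\mathbf p)$ then gives $K^+=F$. It remains to prove the following three claims.

*(a) $\Theta$ is hermitian.* The adjoint form has the kernel obtained by reversing both lists, negating all entries and conjugating. Reversal preserves the sign of a matching. Moreover,
$$d(-k',-k)=d(k,k'),\qquad\overline{w^+(-k',-k)}=-w^+(k,k'),\qquad\overline{f_+(-p,-q)}=f_+(p,q).$$
By the parity of $R$, the function $G_C^+$ acquires the factor $(-1)^{\#(\pi\setminus C)}$. This cancels the signs coming from the $w_e^+$. So (15) is invariant.

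*(b) $A^\pm$ commutes with $\psi_1(h)$ and $\psi_2(h)$ for $h\in\mathcal T_\mp$.* By symmetry it suffices to treat $\psi_1$. The anticommutation relations show that, for either sign of $k$, the matrix element of $[c_1(k),A]$ between the vectors in (13) is
$$(-1)^{\#\mathbf p+\#\mathbf q^<}\Big(K(k,\mathbf p;\mathbf q)-\sum_j(-1)^{j-1}d(k,p_j)\,K(\mathbf p\setminus p_j;\mathbf q)\Big).\tag{16}$$
For $k>0$ the first term comes from $c_1(k)A$, and the sum comes from moving $c_1(k)$ in $Ac_1(k)$ to the right. For $k<0$ the first term comes from $Ac_1(k)$, and the sum comes from moving $c_1(k)$ in $c_1(k)A$ to the left.

For $K=K^\pm$, the sum in (16) cancels exactly those terms of (15) in which the pair containing $k$ belongs to $C$. Each remaining term depends on $k$ only through $w^\pm(k,p_j)G_C^\pm$, for some $j$.

Smear such a term with $h(k)$ and a test function in the other variables. By Fubini's theorem for tensor products of distributions we may apply $w^\pm(k,p_j)$ first, as a limit $\varepsilon\downarrow0$. For fixed non-zero values of the other variables, the $k$-integral is
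$$\int h(k)\,\frac{k-p_j}{k+p_j\pm i\varepsilon}\,G^\pm_C(k,\dots)\,dk .$$
The function $G^\pm_C$ extends holomorphically in $k$ to $\mathbb C_\pm$ with a polynomial bound. The function $h$ is holomorphic and rapidly decreasing there. So the integral vanishes by Cauchy's theorem.

*(c) $A^+=SA^-S^*$.* Let $\sigma=\prod_{i,j}f_+(p_i,q_j)/f_-(p_i,q_j)$. By (6), conjugation by $S$ multiplies a kernel by $\sigma$. We must therefore show $K^+=\sigma K^-$.

Insert (14) into (15). Collect terms according to the set $B\subset\pi$ of all pairs carrying a factor $d$. The coefficient of $\operatorname{sgn}\pi\prod_{e\in B}d_e\prod_{e\in\pi\setminus B}w^0_e$ is
$$\Gamma^\pm_B=\sum_{C\subset B}G^\pm_C\prod_{e\in B\setminus C}(\pm ik_e).$$
Because of the delta functions, it need only be evaluated where each $e\in B$ consists of opposite numbers $\{k_e,-k_e\}$, with $k_e>0$.

Let $s_e=s(k_e,\mathbf r)$, where $\mathbf r$ lists the variables of the other species that are not in $B$. The value of $s(k,\mathbf r)$ does not change when a pair of opposite numbers is adjoined to $\mathbf r$. Repeated use of (7) therefore gives
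$$\Gamma_B^\pm=G_B^\pm\sum_{C\subset B}\prod_{e\in B\setminus C}\frac{s_e^{\pm1}-1}2=G_B^\pm\prod_{e\in B}\frac{1+s_e^{\pm1}}2 .$$
Let $\sigma_B$ be $\sigma$ with the variables in $B$ deleted. Then $G_B^+=\sigma_BG_B^-$ by definition, and $\sigma=\sigma_B\prod_{e\in B}s_e$ by (5). Since $1+s_e=s_e(1+s_e^{-1})$, we get $\Gamma_B^+=\sigma\Gamma_B^-$. This proves (c).

By (b) and (c), $\Theta$ commutes with $\psi_i(\mathcal T_-)$ and with $S\psi_i(\mathcal T_+)S^*$ for $i=1,2$. These are the four families in $\mathcal G\cup\tilde{\mathcal G}$. ∎

## 6. The local algebras

### From forms to operators

Consider the odd power sums $I_j=\sum_ip_i^{2j+1}$ and $I_j'=\sum_iq_i^{2j+1}$, for $j\ge0$. They preserve $\mathcal D$, annihilate $\Omega$ and commute with $S$. We have $[I_j,\psi_1(h)]=-\psi_1(k^{2j+1}h)$ and $[I_j,\psi_2(h)]=0$, and symmetrically for $I'_j$.

For a monomial $I$ in these power sums, let $\Theta_I$ be obtained from $\Theta$ by applying $i[I_j,\cdot\,]$ or $i[I_j',\cdot\,]$ once for each factor. Multiplication by $k$ preserves $\mathcal T_\pm$. So, by the Jacobi identity, $\Theta_I$ is again a hermitian form commuting with $\mathcal G\cup\tilde{\mathcal G}$.

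For real $g\in C_c^\infty(\mathbb R^2)$ put $\Theta_I(g)=\int g(x)\alpha_x(\Theta_I)\,dx$. Let $\hat g=\int g(x)U(x)\,dx$, which is multiplication by a rapidly decreasing function of the total energy-momentum. By (9),
$$\Xi:=i^{\deg I}\,\hat g\,I\,F\in\mathcal H ,$$
and $\langle\Phi,\Theta_I(g)\Omega\rangle=\langle\Phi,\Xi\rangle$ for $\Phi\in\mathcal D$. The bound (9) also shows that $\|\Xi\|$ is bounded by a Schwartz seminorm of $g$. So the two-point function is tempered.

**Lemma 6.** *If $\operatorname{supp}g\subset O$, then $\Xi\in\overline{\mathfrak A(O)\Omega}$. The map $X\Omega\mapsto X\Xi$, for $X\in\mathfrak A(O)'$, is a symmetric operator whose closure is affiliated with $\mathfrak A(O)$.*

*Proof.* Let $O=(W+a)\cap(W'+b)$. For $x\in O$ we have $b-x\in W$ and $x-a\in W$. By (1), $\alpha_x(\Theta_I)$ commutes with $\alpha_b(\mathcal G)\cup\alpha_a(\tilde{\mathcal G})$. Hence so does $\Theta_I(g)$.

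Let $\mathcal B$ be the unital $*$-algebra on $\mathcal H$ generated by products of two operators from the same one of these four translated families. By Lemma 3 and the density of $\mathcal T_\pm$ in $L_\pm$, its weak closure is $\alpha_b(\mathcal M)\vee\alpha_a(\mathcal M')=\mathfrak A(O)'$. For $X\in\mathcal B$, hermiticity and commutation give
$$\langle\Xi,X\Omega\rangle=\langle\Omega,\Theta_I(g)X\Omega\rangle=\langle X^*\Omega,\Theta_I(g)\Omega\rangle=\langle\Omega,X\Xi\rangle .$$
Since $\Xi\in\mathcal H$, the two outer expressions are weakly continuous in $X$. Therefore
$$\langle\Xi,X\Omega\rangle=\langle\Omega,X\Xi\rangle\qquad\text{for all }X\in\mathfrak A(O)'.\tag{17}$$

Let $e\in\mathfrak A(O)'$ be the projection onto $(\mathfrak A(O)\Omega)^\perp$. Replacing $X$ by $Xe$ in (17) gives $\langle X^*\Omega,e\Xi\rangle=0$. The vector $\Omega$ is cyclic for $\mathfrak A(O)'\supset\alpha_b(\mathcal M)$, so $e\Xi=0$.

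By (17) we also have $\langle X_1\Xi,X_2\Omega\rangle=\langle X_1\Omega,X_2\Xi\rangle$ for $X_1,X_2\in\mathfrak A(O)'$. So the stated map is well defined and symmetric. It agrees with the form $\Theta_I(g)$ on $\mathcal B\Omega$. It commutes with the unitaries of $\mathfrak A(O)'$, and hence so does its closure. ∎

This proves statement 4.

### Cyclicity of the vacuum

We use the usual Reeh–Schlieder argument in the following form. By the spectrum condition, a function $x\mapsto\langle\Phi,U(x)\Psi\rangle$ that vanishes near $0$ vanishes everywhere.

Let $\mathcal H^\circ\subset\mathcal H$ be the subspace in which particles of both species are present, and let $e^\circ$ be its projection. Fix a double cone $O$ and a vector $\Psi\perp\mathfrak A(O)\Omega$.

*Step 1: $e^\circ\Psi=0$.* Fix a real non-zero $g\in C_c^\infty(O)$. By Lemma 6, $\langle\Psi,U(x)\hat gIF\rangle=0$ for small $x$, and hence for all $x$. Therefore
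$$\langle\Psi,1_{\{H\le E\}}\,\hat g\,IF\rangle=0$$
for every $E$ and every monomial $I$.

Let $\Lambda$ be the disjoint union, over $n,m\ge1$, of the chambers
$$\{0<p_1<\dots<p_{2n}\}\times\{0<q_1<\dots<q_{2m}\}.$$
Then $\mathcal H^\circ=L^2(\Lambda)$. Let $\beta$ be the finite complex measure with density $\overline\Psi\hat gF$ on $\Lambda_E=\Lambda\cap\{H\le E\}$.

The map $\iota=(I_j,I'_j)_{j\ge0}$ is continuous from $\Lambda_E$ to the compact metrizable space $\prod_j[0,E^{2j+1}]^2$. It is injective, because $I_j$ is the $j$-th moment of the measure $\sum_ip_i\delta_{p_i^2}$, and similarly for $I_j'$.

The image measure $\iota_*\beta$ annihilates all polynomials, so it vanishes by the Stone–Weierstrass theorem. For compact $C\subset\Lambda_E$, injectivity gives $\beta(C)=\iota_*\beta(\iota(C))=0$. Hence $\beta=0$.

By Theorem 4, $F$ has no zeros on $\Lambda$. The function $\hat g$ is real analytic and not identically zero on each chamber, so it is non-zero almost everywhere. As $E$ is arbitrary, $\Psi=0$ almost everywhere on $\Lambda$.

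*Step 2: $\Psi=0$.* Choose a double cone $O_0=(W+a_0)\cap(W'+b_0)$ with closure in $O$. By Step 1 applied to $O_0$, there is $A\in\mathfrak A(O_0)$ with $e^\circ A\Omega\ne0$. Choose one-particle vectors $h,h'$ such that
$$N=a^*(h)a(h)\otimes a^*(h')a(h')$$
satisfies $NA\Omega\ne0$. Note that $N=Ne^\circ$.

For small $x$ we have $U(x)AU(x)^*\in\mathfrak A(O)$, and so $U(x)AU(x)^*\Psi\perp\mathfrak A(O)\Omega$. Step 1 gives $e^\circ AU(-x)\Psi=0$ for small $x$, and hence for all $x$. Thus $NAU(x)\Psi=0$ for all $x$. It now suffices to prove
$$\lim_{t\to\infty}\|NA\,U(-t,-t)\Phi\|=\|NA\Omega\|\,\|\Phi\|\qquad(\Phi\in\mathcal H).\tag{18}$$

By uniform boundedness we may restrict to a dense set of vectors. Take $\Phi=Y\Omega$, where $Y$ is a polynomial in $\alpha_{b_0}(\psi_1(\mathcal T_-))$ and $\alpha_{a_0}(\psi_2(\mathcal T_-))$ that is even in each species. For $t\ge0$, the operator $Y_t=\operatorname{Ad}U(-t,-t)(Y)$ is a polynomial of the same kind. So it lies in $\mathfrak A(O_0)'$ and commutes with $A$.

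By the Riemann–Lebesgue lemma, the commutator of $Y_t$ with any fixed smeared creation or annihilation operator tends to zero in norm. Also $U(-t,-t)$ tends weakly to the projection onto $\Omega$. Together these facts give $Y_t^*Y_t\to\|Y\Omega\|^2\,1$ weakly. Hence
$$\|NAY_t\Omega\|=\|NY_tA\Omega\|=\|Y_tNA\Omega\|+o(1)\to\|Y\Omega\|\,\|NA\Omega\|.$$
This proves (18). So $\Psi=0$, and $\Omega$ is cyclic for $\mathfrak A(O)$.

### End of the proof of Theorem 1

The vacuum is separating for $\mathfrak A(O)$, because this algebra lies in a wedge algebra.

The algebra $\bigvee_{O\subset W}\mathfrak A(O)\subset\mathcal M$ is invariant under the boosts, which form the modular group of $\mathcal M$. It has $\Omega$ as a cyclic vector. By Takesaki's theorem [Ta, Theorem IX.4.2], such a subalgebra equals $\mathcal M$. The same argument applies to $\mathcal M'$ and $W'$.

This gives the Bisognano–Wichmann property. It also shows that $\mathfrak A(O)'=\alpha_a(\mathcal M')\vee\alpha_b(\mathcal M)$ is generated by the algebras of double cones spacelike to $O$, which is Haag duality. Statement 2 is proved, and statement 3 follows from (2). ∎

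## 7. Proof of Theorem 2

The representation $U_\mu$ commutes with $S$ and $U$, preserves $\mathcal D$, and satisfies the spectrum condition with unique vacuum. Its adjoint action multiplies the arguments of $\psi_1$ and $\psi_2$ by the multipliers
$$e^{-i(uk+v\mu_1^2/4k)}\qquad\text{and}\qquad e^{-i(vk+u\mu_2^2/4k)} .$$
For $u\le0\le v$, the first is bounded and holomorphic in $\mathbb C_+$ and the second in $\mathbb C_-$. For $v\le0\le u$ the half-planes are exchanged. So (1) holds with $\alpha_x=\operatorname{Ad}U_\mu(x)$, and Lemma 3 and statement 1 follow.

Theorem 4 and Proposition 5 are used as they stand. The new Hamiltonian dominates $P+Q$, so (9) holds for it as well. Lemma 6 and Step 1 of the cyclicity proof carry over with $U_\mu$ in place of $U$.

In Step 2 we keep the massless group $U$ wherever it is written explicitly, while $\alpha$ and $\mathfrak A$ refer to $U_\mu$. The only point to check is that $U(x)AU(x)^*\in\mathfrak A(O)$ for $A\in\mathfrak A(O_0)$ and small $x$.

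On the generators built from $\psi_1$, the map $\operatorname{Ad}U(u,v)$ agrees with $\alpha_{(u,0)}$. On those built from $\psi_2$ it agrees with $\alpha_{(0,v)}$. The vectors $b-b_0$ and $a_0-a$ lie in the open wedge $W$. So (1) shows that $\operatorname{Ad}U(-x)$ maps $\mathfrak A(O)'$ into $\mathfrak A(O_0)'$ for small $x$. Taking commutants gives the required inclusion. The rest of the proof is unchanged. ∎

## 8. Scope

We have not proved the existence of higher Wightman functions of $\Theta$, the split property, or that the short-distance limit is the tricritical Ising model. The proof uses the particular function $\varphi$. Whether the models with S-matrix exactly $e^{i\kappa M^2}$ have local observables is not decided here.

## References

[AL] S. Alazzawi, G. Lechner, *Inverse scattering and local observable algebras in integrable quantum field theories*, arXiv:1608.02359.

[BC] H. Bostelmann, D. Cadamuro, *Towards an explicit construction of local observables in integrable quantum field theories*, arXiv:1806.00269.

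[Bo] H.-J. Borchers, *The CPT-theorem in two-dimensional theories of local observables*, Commun. Math. Phys. 143 (1992) 315.

[BT1] M. Bischoff, Y. Tanimoto, *Construction of wedge-local nets of observables through Longo–Witten endomorphisms. II*, Commun. Math. Phys. 317 (2013) 667.

[BT2] M. Bischoff, Y. Tanimoto, *Integrable QFT and Longo–Witten endomorphisms*, arXiv:1305.2171.

[Bu] D. Buchholz, *Collision theory for waves in two dimensions and a characterization of models with trivial S-matrix*, Commun. Math. Phys. 45 (1975) 1.

[CFK] O. A. Castro-Alvaredo, A. Fring, C. Korff, *Form factors of the homogeneous sine-Gordon models*, arXiv:hep-th/0004089.

[DMS] G. Delfino, G. Mussardo, P. Simonetti, *Correlation functions along a massless flow*, Phys. Rev. D 51 (1995) R6620.

[DT] W. Dybalski, Y. Tanimoto, *Asymptotic completeness in a class of massless relativistic quantum field theories*, Commun. Math. Phys. 305 (2011) 427.

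[GF] F. Gabbiani, J. Fröhlich, *Operator algebras and conformal field theory*, Commun. Math. Phys. 155 (1993) 569.

[HDT] D. X. Horváth, P. E. Dorey, G. Takács, *Roaming form factors for the tricritical to critical Ising flow*, arXiv:1604.05635.

[Ko] K. K. Kozlowski, *On convergence of form factor expansions in the infinite volume quantum Sinh-Gordon model in 1+1 dimensions*, arXiv:2007.01740.

[KS] K. K. Kozlowski, A. Simon, *Wightman axiomatics of the bootstrap construction of the 1+1 dimensional Sinh-Gordon model*, arXiv:2511.10800.

[Le] G. Lechner, *Construction of quantum field theories with factorizing S-matrices*, Commun. Math. Phys. 277 (2008) 821.

[MS] P. Méjean, F. A. Smirnov, *Form factors for principal chiral field model with Wess–Zumino–Novikov–Witten term*, arXiv:hep-th/9609068.

[T1] Y. Tanimoto, *Construction of wedge-local nets of observables through Longo–Witten endomorphisms*, arXiv:1107.2629.

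[T2] Y. Tanimoto, *Noninteraction of waves in two-dimensional conformal field theory*, Commun. Math. Phys. 314 (2012) 419.

[T3] Y. Tanimoto, *Construction of two-dimensional quantum field models through Longo–Witten endomorphisms*, arXiv:1301.6090.

[Ta] M. Takesaki, *Theory of Operator Algebras II*, Springer, 2003.

[Za] Al. B. Zamolodchikov, *From tricritical Ising to critical Ising by thermodynamic Bethe ansatz*, Nucl. Phys. B 358 (1991) 524.
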